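\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mult}{\operatorname{mult}}

\title{\bf Explicit Input Classes for Identification\\ of All Bilinear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many experiments, fixed in advance by a deterministic rule, are needed to
identify an arbitrary discrete-time bilinear system of dimension $n$? We
construct $n^{O(\log^{5/6}n)}$ input sequences that suffice, with no genericity
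assumption. The underlying result is an explicit hitting set of size
$2^{O(\log^{11/6}s)}$ for read-once oblivious algebraic branching programs of
size $s$, in a known variable order and in characteristic zero. This saves a
power of the logarithm in the exponent of the bound $2^{O(\log^2 s)}$ of Forbes
and Shpilka.
\end{abstract}

\section{Introduction}

The question studied here is: \emph{how short a list of inputs can one write
down, knowing only a bound on the dimension, so that the responses determine
every bilinear system?}

For linear systems a single impulse is enough. For continuous-time bilinear
systems, Sontag, Wang and Megretski \cite{SWM} proved that pulses of varying
width identify a generic system, whereas steps do not. They left the complexity
of identification aside. Genericity is a substantial restriction, because
structured models, such as cascades, lie in proper algebraic subsets of the
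parameter space. Without it, a discrete-time system of dimension $n$ can act as
a combination lock, responding to just one binary input word of length $n-1$.
Classical realization theory \cite{Isidori}, and the universal inputs known for
switched systems \cite{PB}, accordingly use all words up to a given length.
Varying the amplitude of the input helps: by the argument of Heintz and Schnorr
\cite{HS}, polynomially many random inputs suffice for all systems at once. The
difficulty is to exhibit a small class that is guaranteed to work.

This difficulty is well known in algebraic complexity under another name. The
output of a discrete-time bilinear system is a product of matrices, each
depending on one input value. Such a product is called a \emph{read-once
oblivious algebraic branching program} (ROABP), and a sufficient input class is
a \emph{hitting set}. Constructing hitting sets for ROABPs is the algebraic
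counterpart of constructing pseudorandom generators for logarithmic space. When
the length, width and degree are at most $s$, Forbes and Shpilka \cite{FS} gave
a hitting set of size $2^{O(\log^2s)}$. Later work removed the need to know the
variable order \cite{AGKS} and improved the bound for small width
\cite{GKS,GG}. For polynomial width all these bounds remain $2^{O(\log^2s)}$;
see the recent account in \cite{KST}. Polynomial bounds were obtained in 2026
for noncommutative branching programs \cite{OAI,BLM} and for polynomials with
few partial derivatives \cite{BLM}. The former results substitute noncommuting
matrices for the variables, and so do not produce input values. The latter class
does not contain general ROABPs.

Informally, our main result is that the exponent $\log^2s$ can be replaced by
$\log^{11/6}s$. It gives an explicit class of $n^{O(\log^{5/6}n)}$ inputs from
which a minimal realization of any system of dimension at most $n$ can be
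computed. We do not reach a polynomial bound.

The construction in \cite{FS} merges neighboring variables in pairs, without
loss of information, and pays a factor $s^{O(1)}$ at each of the $\log s$ levels
of a tree. We use cheaper merges, which do lose information. What is lost is
kept in new variables, on which the polynomial depends with small rank. These
variables are dealt with in later rounds, while the main part is already being
merged higher up. Thus all levels are processed at once and share the same
parameters. This is cheap only when degrees are small, so a second kind of merge
is used to keep the degrees down.

Several tools are borrowed. Our first kind of merge is an algebraic version of
the use of expanders in \cite{INW}. Its analysis combines isotropic position
\cite{Barthe,Forster}, the passage from a spectral gap to dimension expansion
\cite{LZ}, and modifications of lattices as in \cite{Langton}. The second kind
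uses a count of derivatives related to cone-closed bases \cite{FGS}, a
determinant argument of the type used for subspace designs \cite{GK}, and
expander walks \cite{AKS}.

Section~\ref{s-prelim} fixes the terminology, and Section~\ref{s-main} states
the results. Section~\ref{s-merge} analyzes the two kinds of merges, which are
assembled in Section~\ref{s-proofs}. Section~\ref{s-sampled} concerns sampled
continuous-time systems, and Section~\ref{s-final} lists what remains open.

\section{Preliminaries}\label{s-prelim}

\subsubsection*{Systems and I/O Equivalence}

A \emph{bilinear system} of dimension $n$ is a real 4-tuple $(A,N,b,c)$, with
equations
\begin{equation}\label{e-sys}
x(j)=(A+u_jN)\,x(j-1),\qquad x(0)=b\in\R^n,\qquad y(j)=cx(j).
\end{equation}
These are the discrete-time analogues of the systems of type II in \cite{SWM}.
An additive input term (type I) is covered by adjoining a constant state. For a
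word $u=u_1\ldots u_L$ we write
\begin{equation}\label{e-out}
y(u)=c(A+u_LN)\cdots(A+u_1N)b .
\end{equation}
Two systems are \emph{i/o equivalent} if these values agree for all words. A
class of words is \emph{sufficient in dimension $n$} if any two systems of
dimension at most $n$ that agree on it are i/o equivalent.

\subsubsection*{Width and Hitting Sets}

Polynomials have complex coefficients unless stated otherwise. The degree in a
set of variables always means the total degree in that set. For a polynomial $f$
and a set $B$ of variables, let $V_f(B)\subseteq\C[B]$ be the span of the
polynomials obtained by giving values to the other variables. Its dimension is
the rank of the coefficient matrix of $f$ whose rows are indexed by monomials in
$B$ and whose columns are indexed by monomials in the other variables. If
$B\subseteq B'$, then
\begin{equation}\label{e-nest}
V_f(B')\subseteq V_f(B)\otimes\C[B'\setminus B].
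\end{equation}

The \emph{width} of $f(z_1,\ldots,z_L)$ is
$\max_i\dim V_f(\{z_1,\ldots,z_i\})$. By successive rank factorizations
\cite{Nisan}, the width is at most $w$ exactly when $f=M_1(z_1)\cdots M_L(z_L)$
for polynomial matrices with at most $w$ rows and columns, that is, when $f$ has
an ROABP of width $w$. In that case, if $B$ consists of consecutive variables,
then $V_f(B)$ lies in the span of the entries of a subproduct. So it has
dimension at most $w^2$, and its elements have width at most $w^2$.

Let $\Pp(L,w,d)$ be the class of nonzero polynomials in $L$ ordered variables
with width at most $w$ and degree at most $d$. A \emph{hitting set} for a class
is a set of points on which no member vanishes identically.

The polynomial (\ref{e-out}) has width at most $n$. Conversely, a multilinear
ROABP of length $L$ and width $w$ is the output at time $L$ of a system of
dimension $(L+1)w$ whose output is zero at all other times: use one group of
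states for each layer. Hence constructing sufficient classes is equivalent to
constructing hitting sets for multilinear ROABPs.

\subsubsection*{Reductions and Initial Forms}

Let $\mult(f,p)$ be the least order of a partial derivative of $f$ that is
nonzero at $p$. We use the multiplicity form of the Schwartz--Zippel lemma
\cite{DKSS}: if $f\ne0$ and $p$ is uniform in a translate of
$\{1,\ldots,D\}^\ell$, then
\begin{equation}\label{e-sz}
\E\,\mult(f,p)\le(\deg f)/D .
\end{equation}

A \emph{reduction} from a class $\mathcal C$ of nonzero polynomials to another
such class $\mathcal C'$ is a finite list of polynomial maps $\Psi$ over $\Q$
with the following property. For every $f\in\mathcal C$ there is
$f'\in\mathcal C'$ such that
\[
\min_\Psi\,\mult(f,\Psi(p))\le\mult(f',p)\qquad\text{for all }p .
\]
A reduction carries hitting sets for $\mathcal C'$ to hitting sets for
$\mathcal C$. Its \emph{cost} is $O(C)$ if there are $2^{O(C)}$ maps, and their
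values at a rational point of bit size $b$ have bit size $2^{O(C)}b$ and can be
computed in time polynomial in $2^C$ and $b$. Reductions compose, and their
costs add.

Let $\Psi(X';\tau,\beta)$ be a polynomial substitution over $\Q$ in new
variables $X'$, with a scalar parameter $\tau$ and an $a$-tuple of parameters
$\beta$. Suppose that
\[
f\circ\Psi=\tau^e\bigl(\bar f(X';\beta)+O(\tau)\bigr),\qquad\bar f\ne0 .
\]
Any nonzero $f'$ obtained from $\bar f$ by giving complex values to $\beta$ is
called an \emph{initial form} of $f$.

\begin{lemma}\label{l-initial}
Suppose that $f\circ\Psi$ has degree less than $D$ in $(\tau,\beta)$. Then for
each $p$ there is $(\tau,\beta)\in\{1,\ldots,D\}^{a+1}$ with
$\mult(f,\Psi(p;\tau,\beta))\le\mult(f',p)$.
\end{lemma}

\begin{proof}
If a derivative of $f'$ is nonzero at $p$, the same derivative of $f\circ\Psi$
at $p$ is a nonzero polynomial in $(\tau,\beta)$. It is nonzero somewhere on the
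grid. Now apply the chain rule.
\end{proof}

So passing to an initial form is a reduction of cost $O((a+1)\log D)$. If $\Psi$
has to be chosen from a list, in a way that depends on $f$, we add the logarithm
of the length of the list. Every substitution below is given by an explicit
formula whose size and degree are at most exponential in the cost charged for
it, so the requirements on bit size and time hold.

\subsubsection*{Scopes and Merges}

We need a weaker structure than a linear order of the variables. Give each
variable a compact real interval, possibly a point, called its \emph{scope}. A
\emph{cut} is a real number $c$ that is not an endpoint of a scope in use. A
variable is \emph{left}, \emph{right} or \emph{straddling} according to the
position of its scope relative to $c$. Let $\rk_c(f)$ be the rank of the
coefficient matrix of $f$, with rows indexed by left monomials and columns by
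right monomials. The rank is taken over the field generated by the straddling
variables and any other parameters.

This rank cannot increase if we substitute polynomials in left variables and
parameters for the left variables, do likewise on the right, and substitute
polynomials in parameters for the parameters. Here straddling variables count as
parameters. In particular, enlarging scopes cannot increase it. Since a rank
bound is the vanishing of minors, it also survives dividing by $\tau^e$, setting
$\tau=0$, and specializing $\beta$.

For a set $Y$ of variables, put
\[
\Delta_Yf=f-f|_{Y\leftarrow\widetilde Y},
\]
where $\widetilde Y$ is a fresh copy of $Y$, treated as parameters. The number
$\rk_c(\Delta_Yf)$ measures how strongly $f$ depends on $Y$. It is zero exactly
when $f$ does not depend on $Y$.

Let $z_1,\ldots,z_q$ be tuples of the same length. Suppose that each tuple has
one scope, and that these scopes are disjoint and in increasing order. Let
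$\Theta_1,\ldots,\Theta_q$ be polynomial maps, possibly involving $\beta$, whose
Jacobian determinants are not identically zero. The \emph{merge} of the $z_i$
along $\Theta$ is the substitution
\begin{equation}\label{e-merge}
z_i=\Theta_i\bigl(t+\tau(s_1+\cdots+s_{i-1})\bigr),\qquad i=1,\ldots,q .
\end{equation}
It takes nonzero polynomials to nonzero polynomials. The \emph{center} $t$
receives as its scope the convex hull of the old scopes. The scalar components
of $s_i$ receive distinct new points between the scopes of $z_i$ and $z_{i+1}$.

The \emph{order of $f$ along $\Theta$} is the least order of a $z$-derivative of
$f$ that does not vanish identically on $z_i=\Theta_i(t)$. At a generic point of
this variety, $(t,\tau s)$ are local coordinates. So the order equals the
exponent $e$, and the initial form is homogeneous of degree $e$ in the $s_i$.
The same holds for several merges performed together.

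\begin{lemma}\label{l-merge}
Perform merges on disjoint sets of variables, with the same $\tau$ and $\beta$,
and let $f'$ be an initial form. Let $Y$ contain all or none of the variables of
each merge, and let its \emph{successor} $Y'$ be the corresponding set of new
variables. Then, for every cut $c$,
\[
\rk_c(f')\le\rk_c(f),\qquad \rk_c(\Delta_{Y'}f')\le\rk_c(\Delta_Yf),\qquad
\dim V_{f'}(Y')\le\dim V_f(Y).
\]
\end{lemma}

\begin{proof}
Replacing a center $t$ by $t-\tau\sigma$, with $\sigma$ linear in the $s_i$,
changes neither $e$ nor $\bar f$. For each merge whose center straddles $c$, let
$\sigma$ be the sum of the $s_i$ with all components located to the right of $c$
set to zero. We call this \emph{recentering at $c$}. Afterwards a left tuple
$z_i$ involves only $t$ and left variables, a right tuple involves only $t$ and
right variables, and a straddling tuple equals $\Theta_i(t)$. This proves the
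first inequality.

For the second, also apply the substitution to $\widetilde Y$, using the copy
$\widetilde Y'$. Then $\Delta_Yf$ becomes $\tau^e(\Delta_{Y'}\bar f+O(\tau))$.
The third holds because the substitution does not mix $Y$ with its complement.
\end{proof}

\section{Statements of Main Results}\label{s-main}

\begin{theorem}\label{t-id}
There is a deterministic algorithm that, given $n\ge2$, runs in time
$2^{O(\log^{11/6}n)}$ and lists a class $\mathcal U_n$ of input words that is
sufficient in dimension $n$. The words have length less than $2n$ and rational
values in $[0,1]$. A minimal realization of any system (\ref{e-sys}) of
dimension at most $n$ can be computed from its responses to $\mathcal U_n$ with
$2^{O(\log^{11/6}n)}$ arithmetic operations and zero tests.
\end{theorem}

This is a consequence of the following result.

\begin{theorem}\label{t-hit}
There is a deterministic algorithm that, given $s\ge2$, uses
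$2^{O(\log^{11/6}s)}$ bit operations and lists a set $H_s\subset\Q^s$ with the
following property. Over any field of characteristic zero, every nonzero
polynomial of degree at most $s$ that has an ROABP of width at most $s$ in the
order $z_1,\ldots,z_s$ is nonzero at some point of $H_s$.
\end{theorem}

The proof of Theorem~\ref{t-hit} has two parts. From now on $k$ is a
sufficiently large integer, and
\[
W=2^{k^6},\qquad \Lambda=2^{6k^5},\qquad M=k\,2^{4k^5}.
\]

\begin{theorem}\label{t-degree}
There is a reduction of cost $O(k^{10})$ from $\Pp(2^{k^5},W,W)$ to
$\Pp(2^{k^5},W,\Lambda)$.
\end{theorem}

\begin{theorem}\label{t-low}
There is a reduction of cost $O(k^{10})$ from $\Pp(2^{k^5},W,\Lambda)$ to the
class of nonzero constants.
\end{theorem}

For comparison, the construction of \cite{FS} has cost of order
$k^5\cdot k^6=k^{11}$ for these classes.

\section{Proofs of the Merging Lemmas}\label{s-merge}

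\subsection{Some Preliminaries}

We need a version of radial isotropic position (compare \cite{Barthe,Forster}),
and include a proof.

\begin{lemma}\label{l-iso}
Let $U(x)$ be a random subspace of $\C^\rho$, and let $\eta>0$. Suppose that
$\E\dim\pi U(x)\ge\eta j$ for every $j$ and every linear surjection
$\pi:\C^\rho\to\C^j$. Then, for some Hermitian inner product, the orthogonal
projections $\Pi(x)$ onto $U(x)$ satisfy $\E\,\Pi(x)\ge(\eta/2)\,\Id$.
\end{lemma}

\begin{proof}
For Hermitian $\Sigma\ge\Id$, let $g(\Sigma,x)\ge0$ be the logarithm of the
determinant of the compression of $\Sigma$ to $U(x)$. We claim that
$F(\Sigma)=\E\,g(\Sigma,x)-(\eta/2)\log\det\Sigma$ attains its minimum.

Consider a sequence with $\log\det\Sigma\to\infty$. Along a subsequence,
orthonormal eigenbases converge, and the logarithms of the eigenvalues, divided
by their sum, converge to $a_1\ge\cdots\ge a_\rho\ge a_{\rho+1}:=0$. Work in the
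limiting basis, and let $\pi_j$ project onto the first $j$ coordinates. The
pivot set $B(x)$ of $U(x)$ indexes a nonzero Pl\"ucker coordinate, and
$|B(x)\cap\{1,\ldots,j\}|=\dim\pi_jU(x)$. By the Cauchy--Binet formula,
\[
\liminf\frac{g(\Sigma,x)}{\log\det\Sigma}\ \ge\ \sum_{i\in B(x)}a_i
=\sum_j(a_j-a_{j+1})\dim\pi_jU(x).
\]
The right side has expectation at least $\eta$. By Fatou's lemma $F\to\infty$
along the subsequence, which proves the claim.

At a minimizer, differentiate in the admissible direction
$\Sigma^{1/2}H\Sigma^{1/2}$, where $H\ge0$. This gives
$\E\operatorname{tr}(\Pi'(x)H)\ge(\eta/2)\operatorname{tr}H$, where $\Pi'(x)$
projects onto $\Sigma^{1/2}U(x)$. So $\Sigma$ defines the required inner
product.
\end{proof}

\subsection{Merges That Lower Rank}

Let $1/\eta$ be a sufficiently large integer. Define
\[
\Phi(t)=\prod_{p}(t^p-1),\qquad \varphi(t)=\beta\,t\,\Phi(t),\qquad
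\psi(t)=\beta\,\Phi(t),
\]
where $p$ runs over the first $\eta^{-2}$ primes. These polynomials have degree
at most $\eta^{-7}$ in $t$. For large $\beta$, the curve
$(x,y)=(\varphi(t),\psi(t))$ is close to the union of the lines $x=\zeta y$ with
$\Phi(\zeta)=0$. The next lemma says that it behaves like an expander.

\begin{lemma}\label{l-expand}
Let $\kappa$ be an algebraically closed field of characteristic zero with the
cardinality of $\C$, and let $\beta\in\kappa$ be transcendental over $\Q$. Let
$U(x)\subseteq\kappa(x)^\rho$ be a subspace with a polynomial Pl\"ucker vector
of degree at most $d$, where $1\le\rho,d\le2^{\eta^{-1/4}}$. Suppose that
$\dim\pi U(x)\ge\eta j$ for every surjection $\pi:\kappa^\rho\to\kappa^j$. Then,
for $y$ transcendental over $\kappa$, the space
\[
\sum_{t:\ \psi(t)=y}U(\varphi(t))
\]
has codimension at most $\eta\rho$ over the algebraic closure of $\kappa(y)$.
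\end{lemma}

\begin{proof}
There is an isomorphism $\kappa\to\C$ taking $\beta$ to any prescribed
transcendental number. So it is enough to take $\kappa=\C$ and prove the
conclusion for all $\beta$ with $|\beta|$ large in terms of $\rho,d,\eta$. After
canceling common factors, $U(x)$ is defined and continuous for all $x\in\C$. By
semicontinuity of rank, it suffices to find one complex $y$ that works.

Let $\Pi(x)$ be the orthogonal projection onto $U(x)$, and let $\widehat\Pi(e)$
be its Fourier coefficients on the unit circle. Call $U$ \emph{balanced} if
$\widehat\Pi(0)\ge(\eta/2)\Id$. By Lemma~\ref{l-iso}, a constant change of
coordinates makes $U$ balanced.

We first show that, for any balanced $U$ of degree at most $d$,
\begin{equation}\label{e-lines}
\operatorname{codim}\sum_{\Phi(\zeta)=0}U(\zeta y)\le\eta\rho
\end{equation}
for a set of $y$ of positive measure on the circle. Let $\Pi_*(y)$ be the
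average of $\Pi(\zeta y)$, first over the roots of $\zeta^p=1$ and then over
$p$. For $e\ne0$, this averaging multiplies $\widehat\Pi(e)$ by the fraction of
our primes that divide $e$, which is at most $\eta^2\log_2|e|$.

On the circle, the real and imaginary parts of the entries of $\Pi$ are
quotients of trigonometric polynomials of degree at most $d$, with values in
$[-1,1]$. Each is constant or takes every value at most $2d$ times, so its
variation is at most $4d$. Hence the entries of $\widehat\Pi(e)$ have modulus at
most $2d/|e|$. Split Parseval's sum at $X=8\rho d^2\eta^{-4}$, and note that
$\log_2X\le4\eta^{-1/4}$. In the Frobenius norm,
\[
\E_y\|\Pi_*(y)-\widehat\Pi(0)\|^2\le\rho\,\eta^4(\log_2X)^2+8\rho^2d^2/X
\le17\rho\,\eta^{7/2}.
\]
The codimension in (\ref{e-lines}) is $\dim\ker\Pi_*(y)$. Since $U$ is balanced,
this is at most $4\eta^{-2}\|\Pi_*(y)-\widehat\Pi(0)\|^2$. Its mean is therefore
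at most $68\rho\eta^{3/2}<\eta\rho$, which proves (\ref{e-lines}).

Now suppose that there are balanced counterexamples $U_\nu$ with
$\beta_\nu\to\infty$. Along a subsequence their dimension is constant, and their
normalized Pl\"ucker polynomials converge to a nonzero limit, which defines a
family $U$. Then $U_\nu\to U$ locally uniformly outside a finite set, and $U$ is
balanced by bounded convergence. Choose $y$ satisfying (\ref{e-lines}) such that
no $\zeta y$ lies in this finite set. Each root $\zeta$ of $\Phi$ is a limit of
roots $t$ of $\beta_\nu\Phi(t)=y$, and for these $\varphi(t)=ty\to\zeta y$. So
this $y$ works for $U_\nu$ when $\nu$ is large, a contradiction.
\end{proof}

\begin{lemma}\label{l-rank}
In Lemma~\ref{l-merge}, suppose that one of the merges acts on two scalar
variables $x,y\in Y$ along $(\varphi,\psi)$, and creates the variable $s$ at the
point $c$. Let $\rho=\rk_c(\Delta_Yf)$, and suppose that
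$\rho\deg f\le2^{\eta^{-1/4}}$. Then, for the cuts $c^\pm$ immediately on either
side of $c$,
\[
\rk_{c^\pm}(\Delta_{\{s\}}f')\le2\eta\rho .
\]
\end{lemma}

\begin{proof}
We may assume $\rho\ge1$. ``Integral'' will mean having no negative powers of
$\tau$.

\emph{Step 1: matrix form.} In $\tau^{-e}\Delta_Yf$, carry out all the other
merges, recentered at $c$, and the substitution on $\widetilde Y$. Let $\kappa$
be the algebraic closure of the field generated over $\C$ by $\beta$, by
$\widetilde Y'$, and by the variables that now straddle $c$. The coefficient
matrix with respect to the left variables other than $x$ and the right variables
other than $y$ factors as $P(x)Q(y)$. Here $P$ has $\rho$ columns, $Q$ has
$\rho$ rows, and their entries are polynomials of degree at most $\deg f$ over
$\kappa((\tau))$.

By recentering, $P(\varphi(t+\tau s_1))\,Q(\psi(t+\tau s_2))$ is integral.
Modulo $\tau$ it is the coefficient matrix of $\bar f|_{s=s_2-s_1}$, minus a
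term that does not involve $s_1,s_2$. Put $P_i=\tau^iP^{(i)}$ and
$Q_j=\tau^jQ^{(j)}$. Since $\varphi'(t)$ and $\psi'(t)$ are nonzero, Taylor
expansion shows that
\begin{equation}\label{e-integral}
P_i(\varphi(t))\,Q_j(\psi(t))\quad\text{is integral for all }i,j\ge0 .
\end{equation}
Up to nonzero factors, the reductions of these matrices are the coefficients of
$s_1^is_2^j$. We will prove that
\begin{equation}\label{e-goal}
\bigl[P_{i+1}(\varphi(t))\,Q_j(\psi(t))\bigr]_{i,j\ge0}
\quad\text{has rank at most }2\eta\rho\text{ modulo }\tau .
\end{equation}
This says that $(\partial\bar f/\partial s)|_{s=s_2-s_1}$ has rank at most
$2\eta\rho$ when $s_1$ is counted as left and $s_2$ as right. Setting $s_1=0$ or
$s_2=0$, and integrating in $s$, gives the two assertions of the lemma.

\emph{Step 2: a constant lattice.} Let $\Oo=\kappa(x)[[\tau]]$. Let
$\Aa\subset\kappa(x)((\tau))^\rho$ be the $\Oo$-lattice generated by the rows of
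all the $P_i(x)$ and of $\tau^\nu\Id$. We take $\nu$ so large that all
$\tau^\nu Q_j$ are integral. Call a lattice $E$ \emph{constant} if it has a
basis in $\kappa((\tau))^\rho$. For each such $E$, the elementary divisor
theorem gives an $\Oo$-basis $e_1,\ldots,e_\rho$ of $E$ and integers $n_i$ such
that the vectors $\tau^{n_i}e_i$ form a basis of $\Aa$. Choose a constant $E$
that minimizes
\[
\sum_i\max(-n_i,0)+\eta\sum_in_i .
\]
A minimizer exists because this quantity is a nonnegative integer multiple of
$\eta$. Replacing $E$ by $\tau^{-1}E$ increases each $n_i$ by one, so
minimality gives
\begin{equation}\label{e-few}
\#\{i:n_i<0\}\le\eta\rho .
\end{equation}

Using a constant basis, identify $E/\tau E$ with $\kappa(x)^\rho$, and let
$U(x)$ be the image of $\Aa\cap E$. Given a surjection
$\pi:\kappa^\rho\to\kappa^j$, replace $E$ by the preimage of $\ker\pi$, which is
again constant. The first sum is the length of $\Aa/(\Aa\cap E)$, so it
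increases by $\dim\pi U(x)$. The sum $\sum n_i$ decreases by $j$. Hence
$\dim\pi U(x)\ge\eta j$.

We also need the degree of $U$. It is spanned by the reductions of the $e_i$
with $n_i\le0$; let there be $u$ of them. In $\bigwedge^u\Aa$, the least
valuation relative to $\bigwedge^uE$ occurs only in the direction of the wedge
of these $e_i$. It is attained by a wedge of $u$ of the given generators of
$\Aa$. The leading coefficient of that wedge is a Pl\"ucker vector of $U$, and
it is a polynomial in $x$ of degree at most $\rho\deg f$. So
Lemma~\ref{l-expand} applies to $U$.

\emph{Step 3: differentiation.} The operator $\partial=\partial/\partial x$
preserves $E$, because $E$ is constant. For $a=\sum c_i\tau^{n_i}e_i\in\Aa$ we
have
\begin{equation}\label{e-deriv}
\tau\partial a=\tau\sum(\partial c_i)\tau^{n_i}e_i
+\sum c_i\tau^{n_i+1}\partial e_i\ \in\ \tau\Aa+\tau E+Z_1 .
\end{equation}
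Here $Z_1$ is the vector space spanned by the $\partial e_i$ with $n_i<0$. By
(\ref{e-few}), $\dim Z_1\le\eta\rho$.

Let $\Omega$ be the algebraic closure of $\kappa(t)$, and let
$t_1=t,t_2,\ldots$ be the solutions in $\Omega$ of $\psi(t_l)=\psi(t)$. Let
$\Aa_l$ be the $\Omega[[\tau]]$-lattice obtained from $\Aa$ by
$x\mapsto\varphi(t_l)$. Each $t_l$ is transcendental over $\kappa$, so
(\ref{e-integral}) shows that $\Aa_lQ_j(\psi(t))$ is integral for all $l$ and
$j$. The constant lattice $E$ gives the same $\Omega[[\tau]]$-lattice for every
$l$. By Lemma~\ref{l-expand} and Nakayama's lemma,
\[
E\subseteq\sum_l\Aa_l+Z_2
\]
for a vector space $Z_2$ over $\Omega((\tau))$ of dimension at most $\eta\rho$.

Since $P_{i+1}=\tau\partial P_i$, formula (\ref{e-deriv}) puts every row of
every $P_{i+1}(\varphi(t))$ in $\tau\sum_l\Aa_l+Z_1+Z_2$. The integral matrix in
(\ref{e-goal}) is therefore the sum of $\tau$ times an integral matrix and a
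matrix of rank at most $2\eta\rho$. This proves (\ref{e-goal}).
\end{proof}

\subsection{Merges That Lower Degree}

The number $M$ was chosen so that $\binom{M+k}{k}>(M/k)^k=W^4$.

\begin{lemma}\label{l-graph}
Let $F\supseteq\C$ be a field. Let $V$ be an $F$-space of dimension at most
$W^4$ consisting of vector-valued polynomials in $(t,z)$, where $t$ is a
$k$-tuple. Let the entries of a matrix $A$ and a vector $b$ be indeterminates.
Then every nonzero $h\in V\otimes F(A,b)$ has a $z$-derivative of order less
than $M$ that does not vanish identically on $z=At+b$.
\end{lemma}

\begin{proof}
Put $\widehat h(t,\xi)=h(t,At+b+\xi)$, and let $h_e(t,\xi)$ be its nonzero
homogeneous part of lowest degree $e$ in $\xi$. Choose a vector $\xi_0$ over $F$
with $h_e(t,\xi_0)\ne0$. Put $t_0=1$. For $0\le j\le k$, let $\partial_j$ be the
constant vector field in the entries of $(A,b)$ for which
$\partial_j(At+b)=t_j\xi_0$. It acts on $V\otimes F(A,b)$ through the
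coefficients, and
\[
\widehat{\partial_jh}=\partial_j\widehat h-t_j\,\xi_0\cdot\nabla_\xi\widehat h .
\]
So for each multi-index $\alpha$ with $|\alpha|=e$, the element
$\partial^\alpha h$ restricts on $z=At+b$ to
$(-1)^ee!\,t^\alpha h_e(t,\xi_0)$. These $\binom{e+k}{k}$ restrictions are
linearly independent. Hence $\binom{e+k}{k}\le W^4$, and $e<M$.
\end{proof}

A \emph{row} of $f$ is a sequence of disjoint sets of variables
$B_1,\ldots,B_q$, each containing a distinguished $k$-tuple $z_i$, such that
\[
\dim V_f(B_i\cup\cdots\cup B_j)\le W^4\qquad\text{for all }i\le j .
\]
The \emph{space} of the row is $V_f(B_1\cup\cdots\cup B_q)$. Let
$r=\lceil\log_2q\rceil$. A \emph{seed} $p$ is a list of affine maps
$F_1,\ldots,F_r$ of $k$-space; it has $\ell=rk(k+1)$ entries. Put
\[
\Theta^p_i=F_1^{\epsilon_1}\circ\cdots\circ F_r^{\epsilon_r},\qquad
\text{where }\ i-1=\sum_j\epsilon_j2^{j-1},\quad\epsilon_j\in\{0,1\}.
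\]
This map has degree at most $r$ in $p$. Let $\mathcal S_D$ be the grid of seeds
obtained from $\{1,\ldots,D\}^\ell$ by adding $kD$ to the diagonal entries of
the linear parts. For $p\in\mathcal S_D$, all the $\Theta_i^p$ are invertible,
by diagonal dominance.

\begin{lemma}\label{l-row}
Let $V$ be the space of a row, and let the entries of $p$ be indeterminates.
Every nonzero $h\in V\otimes\C(p)$ has order less than $qM$ along $\Theta^p$.
\end{lemma}

\begin{proof}
Divide the row into consecutive runs of $2^j$ sets, the last possibly shorter.
Consider a run of $a$ sets, with union $B$. We claim that taking all
$z$-derivatives of order at most $(a-1)M$, and restricting them to the affine
space defined by $F_1,\ldots,F_j$, is injective on
$V_f(B)\otimes\C(F_1,\ldots,F_j)$. The case $j=r$ is the lemma, and the case
$j=0$ is trivial.

Suppose that a run for $j+1$ consists of two runs for $j$, of lengths $a_0$ and
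$a_1$; if it consists of one, there is nothing to prove. By (\ref{e-nest}), the
tensor product of the two injective maps is injective on
$V_f(B)\otimes\C(F_1,\ldots,F_j)$. Its image is a space of dimension at most
$W^4$ of vector-valued polynomials in two $k$-tuples $t,t'$. Apply
Lemma~\ref{l-graph} with $t'=F_{j+1}(t)$. By the chain rule, only derivatives of
order at most $(a_0-1)M+(a_1-1)M+M$ are used.
\end{proof}

For Theorem~\ref{t-degree} we need a version with explicit seeds that still
holds for all elements of $V$ at once.

\begin{lemma}\label{l-uniform}
Given $q$ and $D$, one can list $D^\ell2^{O(k^6)}$ families
$\Theta=(\Theta_1,\ldots,\Theta_q)$ with the following properties. The maps
$\Theta_i$ have nonzero Jacobian determinants, degree at most one in a scalar
$\beta$, and degree at most $30(r+1)k^6$ in $t$. For any collection of at most
$W$ rows of length $q$, some listed family works for all of them, in this sense:
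if the space $V$ of a row has degree at most $d$ in the $z_i$, then every
nonzero $h\in V\otimes\C(\beta)$ has order at most $qM+2rd/D$ along $\Theta$.
\end{lemma}

\begin{proof}
Fix a row. For $p\in\mathcal S_D$, let $U(p)\subseteq V$ be the subspace of
elements whose order along $\Theta^p$ exceeds $qM+2rd/D$.

\emph{One seed.} Let $V'\subseteq V$ have dimension $a$. Consider the matrix
whose columns correspond to a basis of $V'$, and list the coefficients of its
derivatives of order less than $qM$ restricted to $\Theta^p$. By
Lemma~\ref{l-row}, some $a\times a$ minor is a nonzero polynomial in $p$. Its
degree is at most $ard$. By the chain rule, the column of an element of $U(p_0)$
vanishes at $p_0$ to order more than $2rd/D$. So the multiplicity of the minor
at $p_0$ is at least $(\lfloor2rd/D\rfloor+1)\dim(V'\cap U(p_0))$. Now
(\ref{e-sz}) gives
\[
\E_p\dim(V'\cap U(p))\le a/2 .
\]
Thus the annihilators $U(p)^\perp\subseteq V^*$ satisfy Lemma~\ref{l-iso} with
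$\eta=1/2$. Let $P_p$ be the projections onto their orthogonal complements, for
the resulting inner product. Then $\E\,P_p\le\frac34\Id$.

\emph{A walk of seeds.} The number $D^\ell$ is a square. So a fixed power of the
Gabber--Galil graph \cite{GaGa}, with loops added, is an explicit regular graph
of bounded degree on $\mathcal S_D$ whose nontrivial normalized eigenvalues have
modulus at most $1/8$. Let $p_1,\ldots,p_T$ be a random walk on it, with
$T=30k^6$.

The map $X\mapsto P_pXP_p$ is an orthogonal projection for the Frobenius inner
product. Its mean is at most $\frac34\Id$, because
$\|P_pXP_p\|^2\le\|P_pX\|^2$. On matrix-valued functions of $p$, let $\mathbf P$
be the direct sum of these projections, and let $\mathbf W$ be the walk
operator. Splitting $\mathbf W$ into averaging and a remainder gives
$\|\mathbf{PWP}\|\le\frac34+\frac18$. Therefore
\[
\E\,\|P_{p_T}\cdots P_{p_1}\|^2
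=\bigl\langle\Id,(\mathbf{PWP})^{T-1}\Id\bigr\rangle
\le W^4(7/8)^{T-1}<1/W .
\]
If $\bigcap_jU(p_j)\ne0$, then the $P_{p_j}$ have a common nonzero fixed vector,
and the Frobenius norm on the left is at least one. So some walk has
$\bigcap_jU(p_j)=0$ for all the given rows.

\emph{Joining the seeds.} For each walk, let $\chi$ be the polynomial curve of
degree less than $T$ with $\chi(j)=p_j$. The listed family is
\[
\Theta_i(t)=\Theta_i^{\chi(t_1)}\Bigl(\beta\prod_{j=1}^T(t_1-j),\ t_2,\ldots,t_k\Bigr).
\]
Given $j$ and $a\in\C$, as $\beta\to\infty$ we can solve
$\beta\prod_l(t_1-l)=a$ with $t_1\to j$. Then
$\Theta_i(t)\to\Theta_i^{p_j}(a,t_2,\ldots,t_k)$ for all $i$. Suppose that a
nonzero $h\in V[\beta]$ had order more than $qM+2rd/D$ along $\Theta$. Passing
to this limit would put its leading coefficient in $\beta$ in every $U(p_j)$,
which is impossible for a good walk. The same limit shows that no nonzero
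polynomial over $\C(\beta)$ vanishes on the image of a single $\Theta_i$. So the
Jacobian determinants are nonzero.
\end{proof}

\section{Proofs of Main Results}\label{s-proofs}

\subsection{Some Preliminaries}

Theorems~\ref{t-degree} and \ref{t-low} use the same framework. Take a complete
$K$-ary tree of height $m$, where $K^m=2^{k^5}$. Leaves have level zero. Give
each node $\mu$ an interval $J_\mu$, so that the intervals of its children are
disjoint, are in order, and lie in the interior of $J_\mu$. The rest of $J_\mu$
consists of the \emph{gaps} of $\mu$: two end gaps and $K-1$ inner gaps.

Between rounds, the variables are as follows. Each nonroot node $\nu$ has a
tuple $x_\nu$ with scope $J_\nu$, whose first $k$ components are called $t_\nu$.
Each inner gap contains some scalar \emph{point variables}, whose scopes are
distinct points. Let $I(\mu)$ be the set of variables whose scopes lie in the
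interior of $J_\mu$, and let $S(\mu)=I(\mu)\cup x_\mu$. The current polynomial
is always called $f$. Between rounds it satisfies
\begin{equation}\label{e-inv}
\rk_c(f)\le W\ \text{ for all cuts }c,\qquad
\dim V_f(I(\mu))\le W^2\ \text{ for all }\mu .
\end{equation}
At the start, the original variables are the first components of the leaf
tuples, and there are no point variables. All other variables are dummies, on
which $f$ does not depend. Then (\ref{e-inv}) holds.

Fix an internal node $\mu$. Group the point variables in each of its gaps into
consecutive $k$-tuples, adding dummies if necessary. Give each group the convex
hull of its points as scope. List these groups, together with the sets $S(\nu)$
of the children, from left to right. In $S(\nu)$ we distinguish $t_\nu$. We call
this list the \emph{row of $\mu$}. Its union is $I(\mu)$.

It is a row in the earlier sense. Indeed, $V_f(I(\mu))$ has a basis of at most
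$W^2$ specializations $h$ of $f$. Each has rank at most $W$ at both ends of any
run $B$ of the list, so $\dim V_h(B)\le W^2$. Hence $\dim V_f(B)\le W^4$.

Since the rows of different nodes are nested, we use the following observation.

\begin{lemma}\label{l-nest}
Let the sets of variables $B_i$ be distinct and pairwise nested or disjoint. Let
$\mathcal J_i$ be a linear operator that acts only on variables of $B_i$ lying
in no $B_j\subsetneq B_i$. Suppose that $\mathcal J_i$ is injective on
$V_f(B_i)$, over a field common to all $i$. Then the product of the
$\mathcal J_i$ is injective on $V_f(B)$ for any $B\supseteq\bigcup B_i$.
\end{lemma}

\begin{proof}
Apply the operators of larger sets first. Those applied before $\mathcal J_i$
act outside $B_i$. By (\ref{e-nest}), their result lies in the tensor product of
$V_f(B_i)$ with another space, and $\mathcal J_i$ is injective there.
\end{proof}

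In each round, merges at every internal node $\mu$ consume the tuples of its
children and the point variables in its gaps. They produce a new tuple $x_\mu$,
also at the root, and new point variables. We then enlarge the scope of $x_\mu$
to $J_\mu$, and give the leaves new dummy tuples. Apart from dummies,
\begin{equation}\label{e-succ}
\text{the new set }S(\mu)\text{ is the successor of the old set }I(\mu).
\end{equation}
By Lemma~\ref{l-merge}, we now have $\rk_c(f)\le W$ and
$\dim V_f(S(\mu))\le W^2$. The round ends with the following operation, which
removes the root tuple.

\begin{lemma}\label{l-tie}
Suppose that $\rk_c(f)\le W$ and $\dim V_f(S(\mu))\le W^2$ for all $c$ and
$\mu$. \emph{Tie} the tuples together by the substitution
\[
x_{\rm root}=\beta,\qquad x_\nu=x_{{\rm parent}(\nu)}+\tau x'_\nu ,
\]
where $x'_\nu$ takes the place of $x_\nu$. Then an initial form satisfies
(\ref{e-inv}). Neither the degree in $I(\mu)$ nor $\rk_c(\Delta_{I(\mu)}f)$, for
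$c$ in a gap of $\mu$, increases.
\end{lemma}

\begin{proof}
Each $x_\nu$ is replaced by a linear expression in $\beta$ and in new variables
whose scopes contain $J_\nu$. So $\rk_c(f)$ does not increase. New variables in
$I(\mu)$ enter only old variables in $I(\mu)$, which gives the degree bound. The
other new variables that enter $I(\mu)$ straddle all gaps of $\mu$. So the
corresponding substitution on the copy of $I(\mu)$ involves only parameters,
which gives the bound for $\Delta_{I(\mu)}f$.

Now fix $\mu$, and replace $\beta$ by $\beta-\tau\sum x'_\nu$, where the sum is
over the nonroot nodes on the path from $\mu$ to the root, including $\mu$. This
does not change $\bar f$. Afterwards $x_\mu=\beta$. So the old variables in
$S(\mu)$ involve only new variables in $I(\mu)$, and the other old variables
involve none of these. Hence $\dim V_{f'}(I(\mu))\le\dim V_f(S(\mu))\le W^2$.
\end{proof}

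\subsection{Proof of Theorem~\ref{t-degree}}

Take $K=2^{k^2}$, $m=k^3$ and $x_\nu=t_\nu$. We perform $R=3k^3$ rounds. Each
round adds one $k$-tuple to every inner gap. So in a given round all rows have
the same length, which is at most $q:=K(R+1)$. Put
\[
r=\lceil\log_2q\rceil,\qquad\varepsilon=2^{-k^3},\qquad D=2r/\varepsilon,
\qquad G=30(r+1)k^6 .
\]
A round has two steps. First, merge all rows along one family from
Lemma~\ref{l-uniform} that works for all of them, and take an initial form.
Second, tie the tuples.

Let $d_v$ be the largest degree of $f$ in $I(\mu)$ over nodes $\mu$ of level
$v$, so that $d_0=0$. We claim that the new values satisfy
\begin{equation}\label{e-degrec}
d_v'\le KG\,d_{v-1}+e_v,\qquad\text{where }\
e_v=\sum_{i=1}^vK^{v-i}(qM+\varepsilon d_i).
\end{equation}
By Lemma~\ref{l-tie}, it is enough to check this before tying. By
(\ref{e-succ}), the degree in the new node tuples within each child's set
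$S(\nu)$ is at most $Gd_{v-1}$. It remains to bound the degree in the point
variables of $I(\mu)$.

Apply Lemma~\ref{l-nest} to the rows at or below $\mu$. The operators take
derivatives up to the orders in Lemma~\ref{l-uniform} and restrict them. It
follows that each nonzero $h\in V_f(I(\mu))\otimes\C(\beta)$ has order at most
$e_v$ in $\tau$ after the merges. So its leading coefficient has degree at most
$e_v$ in the point variables. Choose a basis $h_i$ of this space whose leading
coefficients are linearly independent, and write $f=\sum h_ig_i$, with the $g_i$
in the variables outside $I(\mu)$. The leading terms of the summands cannot
cancel. So $\bar f$ also has degree at most $e_v$ in the point variables of
$I(\mu)$. This proves (\ref{e-degrec}).

Induction on $j$, using (\ref{e-degrec}) and summing geometric series, shows
that after $j$ rounds
\[
d_v\le4qM(4KG)^v+W(KG/\varepsilon)^v(3\varepsilon)^j .
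\]
All degrees are therefore $2^{O(k^6)}$. For $v=m$ and $j=R$, the first term is
$2^{5k^5+O(k^3\log k)}$ and the second is less than one. The final polynomial
thus has degree at most $\Lambda$.

In each round, choosing the family costs $\ell\log D+O(k^6)=O(k^7)$, since
$\ell=O(k^4)$. The initial form of the merges costs $O(k^6)$. Tying uses $k+1$
parameters and costs $O(k^7)$. The total is $O(k^{10})$.

The final polynomial has multiplicity at most $\Lambda$ at the origin. So the
original polynomial has multiplicity at most $\Lambda$ at one of the
$2^{O(k^{10})}$ images $p$ of the origin under the reduction. Its initial form
under $z=p+\tau z'$ belongs to $\Pp(2^{k^5},W,\Lambda)$. This proves
Theorem~\ref{t-degree}.\qed

\subsection{Proof of Theorem~\ref{t-low}}

Take $K=2^k$, $m=k^4$ and $x_\nu=(t_\nu,y_\nu)$, with $y_\nu$ scalar. We perform
$R=3k^4$ rounds. Each round will add at most $2k$ variables to an inner gap,
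dummies included. So the children of a node and the point variables in its gaps
number at most $2^{2k}$ in total. Put
\[
\varepsilon=2^{-k^2},\qquad\eta=2^{-2k-1}\varepsilon,\qquad
G=\eta^{-14k},\qquad D=12kRG .
\]
Thus $G$ and $D$ are $2^{O(k^3)}$. Besides (\ref{e-inv}), we maintain the
following after $j$ rounds:
\begin{equation}\label{e-deginv}
\text{$f$ has degree $\le\Lambda$ in the $y_\nu$, and degree
$\le(1+2jG)\Lambda$ in the other variables.}
\end{equation}
A round has four steps. Each is performed at all internal nodes at once, and an
initial form is taken after each substitution.

\medskip\noindent\emph{Step 1: lower the degree in the point variables.} Merge
every row along $\Theta^p$, with one seed $p\in\mathcal S_D$. The center at
$\mu$ is the new $t_\mu$.

To choose $p$, first let it be indeterminate. By Lemmas~\ref{l-row} and
\ref{l-nest}, some derivative of $f$ of order at most
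$2^{k^5}2^{2k}M\le\Lambda/2$ remains nonzero when all rows are restricted to
$\Theta^p$. A nonzero coefficient of this restriction is a polynomial in $p$ of
degree at most $2k\cdot3RG\Lambda$. By (\ref{e-sz}), it has multiplicity at most
$\Lambda/2$ at some $p\in\mathcal S_D$. By the chain rule, $f$ has order at most
$\Lambda$ along the merges with this seed. So the initial form has degree at
most $\Lambda$ in the point variables. Its degree in the $t_\mu$ is at most
$(1+2jG)\Lambda$, because the maps are affine.

\medskip\noindent\emph{Step 2: lower the rank.} At each node $\mu$, list from
left to right the variables $y_\nu$ of its children and the point variables in
its gaps. Merge consecutive pairs along $(\varphi,\psi)$. The centers, together
with an unpaired last entry if there is one, form the next list. The new
variables $s$ stay behind as point variables. After at most $2k$ such phases a
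single center $u_\mu$ remains.

Before this step, the listed variables had degree at most $2\Lambda$. Each phase
multiplies degrees by at most $\eta^{-7}$. So the degree in the $u_\mu$ and the
new point variables together is at most $2G\Lambda$. Enlarge the scope of
$(t_\mu,u_\mu)$ to $J_\mu$, so that (\ref{e-succ}) holds.

\medskip\noindent\emph{Step 3: lower the degree in the new scalar centers.}
Substitute
\[
u_\mu=a\cdot t_\mu+b+\tau y_\mu ,
\]
with one choice of $(a,b)\in\{1,\ldots,D\}^{k+1}$. For indeterminate $(a,b)$,
apply Lemma~\ref{l-graph} to each $V_f(S(\mu))$, and then apply
Lemma~\ref{l-nest}. The order in $\tau$ is at most $2^{k^5}M\le\Lambda/2$. As in
Step 1, some point of the grid increases this by at most
$2G\Lambda/D\le\Lambda/2$. So the degree in the $y_\mu$ is at most $\Lambda$,
and (\ref{e-deginv}) holds with $j+1$ in place of $j$. The substitution acts
within single tuples, so it increases none of the ranks or dimensions under
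consideration.

\medskip\noindent\emph{Step 4.} Tie the tuples $(t_\mu,y_\mu)$. This restores
(\ref{e-inv}). It preserves (\ref{e-deginv}), because it is linear and does not
mix the $t$ and $y$ components.

\medskip
All degrees are $2^{O(k^5)}$. The seed in Step 1 has $O(k^3)$ entries of
$O(k^3)$ bits each. Step 2 has $O(k)$ phases, each of cost $O(k^5)$. Step 3
costs $O(k^5)$, and Step 4 has $k+2$ parameters, each of cost $O(k^5)$. So a
round costs $O(k^6)$, and all rounds together cost $O(k^{10})$.

It remains to show that the final polynomial is constant. Put $\rho_0=0$, and
for $v\ge1$ let
\[
\rho_v=\max\bigl\{\rk_c(\Delta_{I(\mu)}f):\ \mu\text{ has level }v,\
c\text{ is a cut in a gap of }\mu\bigr\}.
\]
By (\ref{e-inv}), $\rho_v\le2W$.

\begin{lemma}\label{l-rec}
After one round, the new values satisfy
$\rho_v'\le K\rho_{v-1}+\varepsilon\rho_v$.
\end{lemma}

\begin{proof}
Steps 3 and 4 do not increase these ranks, so consider $f$ at the end of Step 2.
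Let $\mu$ have level $v$. The new set $I(\mu)$ is a union of linearly ordered
\emph{pieces}: the sets $S(\nu)$ of its children, and the single point variables
in its gaps. We first bound $\rk(\Delta_Bf)$ at the two cuts adjacent to each
piece $B$.

Let $B=S(\nu)$. If $\nu$ is a leaf, then $B$ consists of dummies and the ranks
are zero. Otherwise $B$ is the successor of the old $I(\nu)$. Before the scopes
are enlarged, Lemma~\ref{l-merge} gives $\rk_c(\Delta_Bf)\le\rho_{v-1}$ for $c$
in either end gap of $\nu$. At that moment the only variables straddling such a
cut are the new tuples of the strict ancestors of $\nu$. So it divides the
variables exactly as the cut just outside the same end of $J_\nu$ does after the
enlargement. Both adjacent ranks are therefore at most $\rho_{v-1}$.

Let $B=\{s\}$. Every point variable now present was created in Step 2. When $s$
was created, the current successor $Y$ of the old $I(\mu)$ satisfied
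$\rk_c(\Delta_Yf)\le\rho_v$ at the position $c$ of $s$, by Lemma~\ref{l-merge}.
The size condition of Lemma~\ref{l-rank} holds, since
$\rho_v\deg f\le2^{O(k^6)}$ while $\eta^{-1/4}\ge2^{k^2/4}$. So both adjacent
ranks were at most $2\eta\rho_v$. By Lemma~\ref{l-merge}, the later phases do
not increase them.

Now let $c$ be any cut in a gap of $\mu$. Write $\Delta_{I(\mu)}f$ as a
telescoping sum, replacing the pieces by their copies one at a time. Take first
the pieces to the left of $c$ and then those to the right, in both cases moving
away from $c$. When a piece $B$ is replaced, all pieces between $B$ and $c$ have
already become parameters. So the rank of that term at $c$ is at most the rank
of $\Delta_Bf$ at the adjacent cut facing $c$. Summing gives
\[
\rk_c(\Delta_{I(\mu)}f)\le K\rho_{v-1}+2^{2k}\cdot2\eta\rho_v
=K\rho_{v-1}+\varepsilon\rho_v .\qedhere
\]
\end{proof}

By induction, after $j$ rounds
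$\rho_v\le2W(K/\varepsilon)^v(2\varepsilon)^j$. For $v=m$ and $j=R$, the binary
logarithm of the right side is
\[
1+k^6+k^4(k+k^2)-3k^4(k^2-1)<0 .
\]
So $\rho_m=0$. Every variable belongs to $I({\rm root})$, and hence $f$ is a
nonzero constant. This proves Theorem~\ref{t-low}.\qed

\subsection{Proof of Theorem~\ref{t-hit}}

The coefficients of a polynomial over a field of characteristic zero generate a
field that embeds in $\C$. So we may work over $\C$. Let $k$ be the least
sufficiently large integer with $W\ge s^3$; then $k=O(\log^{1/6}s)$.
Theorems~\ref{t-degree} and \ref{t-low} give a hitting set for
$\Pp(2^{k^5},W,W)$ in time $2^{O(k^{10})}$. By interpolation, we find a
polynomial curve $\Gamma$ of degree $2^{O(k^{10})}$ through all its points.

Let $f\in\Pp(L,s,s^3)$ with $L\le s$. Divide the variables into consecutive
blocks $B$ of length $2^{k^5}$, padding the last with dummies. The elements of
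$V_f(B)$ have width at most $s^2$ and degree at most $s^3$. So restriction to
$\Gamma$ is injective on each $V_f(B)$. Since $f$ lies in the tensor product of
these spaces, it remains nonzero under
\[
z_B=\Gamma(\beta+\tau u_B).
\]

A basis of the restriction of $V_f(B)$ has a nonzero Wronskian. So at the
indeterminate point $\beta$, this space has a basis with distinct orders of
vanishing, all less than $s^2$. Expanding $f$ in the product of these bases
shows that an initial form has degree less than $s^2$ in each $u_B$. Its width
is at most $s$. We obtain a reduction of cost $O(k^{10})$ from $\Pp(L,s,s^3)$ to
$\Pp(\lceil L/2^{k^5}\rceil,s,s^3)$.

Since $s\le2^{k^6}$, at most $k$ such reductions leave a univariate polynomial
of degree at most $s^3$. Any $s^3+1$ integers hit it. The total cost is
$O(k^{11})=O(\log^{11/6}s)$.\qed

\subsection{Proof of Theorem~\ref{t-id}}

Invertible affine changes of the individual variables preserve width and degree.
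So we may assume that $H_n\subset[0,1]^n$. Let $\mathcal H$ be the set of all
prefixes of length less than $n$ of points of $H_n$, including the empty word.
Put
\[
\mathcal U_n=\{pq,\ p0q,\ p1q:\ p,q\in\mathcal H\}.
\]

Let $(A,N,b,c)$ be a minimal realization of the unknown system, of dimension
$n_0\le n$. It is span-reachable and observable, and words of length less than
$n$ suffice for both properties \cite{Isidori,SWM}. For a word $p$, write $T_p$
for the matrix product in (\ref{e-out}). Suppose that a row vector $\xi$
annihilates $T_pb$ for all $p\in\mathcal H$. For each $L<n$, the polynomial
$\xi T_{u_1\ldots u_L}b$ has width and degree at most $n$ and vanishes on $H_n$,
so it is zero. Hence $\xi=0$. Thus the matrix $X$ with columns $T_pb$ has rank
$n_0$. Likewise, the matrix $O$ with rows $cT_q$ has rank $n_0$.

The responses to $\mathcal U_n$ are the entries of $OX$, $OAX$ and $O(A+N)X$.
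Choose a nonsingular submatrix $O_1X_1$ of $OX$ of maximal size. Then
\[
(O_1X_1)^{-1}O_1AX_1,\qquad(O_1X_1)^{-1}O_1NX_1,\qquad
(O_1X_1)^{-1}O_1b,\qquad cX_1
\]
can be computed from the responses, and form a 4-tuple similar to $(A,N,b,c)$.
Two systems with the same responses give the same 4-tuple, so they are i/o
equivalent.\qed

\section{A Remark on Sampled Controls}\label{s-sampled}

Consider a continuous-time system $\dot x=(A+uN)x$, $x(0)=b$, $y=cx$. Hold the
input constant on intervals of a fixed length $\delta$, and read the output at
their endpoints. As the example in \cite{SWM} illustrates, sampling can hide
differences between systems. One can still ask which inputs determine the
\emph{sampled} behavior. The transition matrix $e^{\delta(A+uN)}$ is not
polynomial in $u$, but our inputs work once an offset and a gain are allowed to
vary.

\begin{proposition}
Let $s=8n^3$, and let $\Omega\subseteq\R^2$ be open and nonempty. Suppose that
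two continuous-time bilinear systems of dimension at most $n$ have the same
sampled outputs for the inputs
\[
u_j=\alpha+\theta p_j\quad(1\le j\le2n),\qquad p\in H_s,\quad
(\alpha,\theta)\in\Omega .
\]
Then they have the same sampled outputs for all input sequences.
\end{proposition}

\begin{proof}
The difference of the outputs at step $L$ has the form
$F=c\,T(u_L)\cdots T(u_1)b$, where $T$ is an entire matrix function of size at
most $2n$. The spans of the states reachable in at most $L$ steps stabilize by
$L=2n$. So if the sampled behaviors differ, then $F\ne0$ for some $L\le2n$.

Choose $\alpha$ at which the Wronskian of a basis of the span of the entries of
$T$ is nonzero. As in the proof of Theorem~\ref{t-hit}, the lowest homogeneous
part of $F(\alpha+z_1,\ldots,\alpha+z_L)$ has degree less than $4n^2$ in each
variable, and width at most $2n$. It is therefore nonzero at some $p\in H_s$. So
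$F(\alpha+\theta p)$ is a nonzero entire function of $(\alpha,\theta)$, and it
cannot vanish on $\Omega$.
\end{proof}

\section{Conclusions and Final Remarks}\label{s-final}

An explicit class of $n^{O(\log^{5/6}n)}$ inputs identifies every discrete-time
bilinear system of dimension at most $n$. Since Theorem~\ref{t-hit} allows
arbitrary polynomial dependence on each variable, it also gives sufficient
classes for state-affine systems $x(j)=A(u_j)x(j-1)$ with polynomial $A$.

We have not optimized the exponent $11/6$, and the implied constants are large.
The main remaining question is whether there are explicit classes of polynomial
size. Our proof uses the known order of the variables, which for a control
system is the order of time. It also uses characteristic zero, through both
derivatives and Hermitian inner products.

Finally, the data here are exact, and the rational input values may have as many
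as $2^{O(\log^{11/6}n)}$ digits. We make no claim about sensitivity to noise.
Input design for noisy, partially observed bilinear systems is discussed
in~\cite{Sattar}.

\end{document}
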